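\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\vp{\varphi}
\def\ga{\gamma}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cW}{{\mathcal W}}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Shock layers and large-time behavior for viscous conservation
laws on the real line: nonconvex flux and arbitrary bounded data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bounded solutions of $u_t+f(u)_x=\e u_{xx}$ on the real line,
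where $f$ is a $C^2$ function. Formal asymptotics predict that, for
small $\e$, such a solution is uniformly close to an entropy solution
away from shocks and close to a viscous profile near each shock. This
has been justified when the entropy solution has a prescribed
structure, for example when it is piecewise smooth. We justify it for
every bounded entropy solution, outside a countable set of interaction
points, provided that $f$ is not affine on any interval. This condition
is necessary. We also show that the points at which a solution is not
locally close to a traveling wave can be covered, in any compact set, by
squares of side $\e$ whose number is bounded independently of $\e$ and
the data. For $\e=1$, this leaves $O(\log T)$ exceptional unit squares
in a cone of height $T$, which is optimal. With no condition on $f$, the
bound is $O(\sqrt T)$, and every bounded solution spends almost all of
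its time near steady states. The proofs rest on the geometry of spatial
trajectories of entire solutions and on a count of sign changes.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction and main results}

\subsection{Background}
Let $u^\e$ be the bounded solution of the problem
\begin{align}
u_t+f(u)_x&=\e u_{xx}, &&x\in\R,\ t>0,\label{eq}\\
u(x,0)&=u_0(x), &&x\in\R,\label{ic}
\end{align}
where $\e>0$, $f\in C^2(\R)$, and $u_0\in L^\infty(\R)$. It is classical
for $t>0$. As $\e\to0$, it converges in $L^1_{loc}$ to the entropy
solution $\bar u$ of
\begin{equation}\label{inv}
\bar u_t+f(\bar u)_x=0
\end{equation}
with the same initial value \cite{Kr}.

Convergence in $L^1_{loc}$ gives no information about thin layers. The
method of matched asymptotic expansions predicts much more. Away from
shocks, the convergence should be uniform. Near a shock, $u^\e$ should
look like $\vp((x-\xi(t))/\e)$, where $\vp$ is the traveling wave
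joining the states on the two sides. Other patterns should occur only
where waves collide. The main question of this paper is whether this
picture is correct for \emph{every} bounded entropy solution.

The known results start from a limit $\bar u$ whose structure is given.
Goodman and Xin \cite{GX} and Yu \cite{Yu} treat piecewise smooth
solutions with finitely many noninteracting shocks, for systems as well.
For scalar equations, there are pointwise estimates for piecewise smooth
solutions \cite{TT} and expansions past a collision of shocks \cite{BD}
or up to a nondegenerate formation of a shock \cite{CG}. Recently,
Bressan, Caravenna and Shen \cite{BCS} identified the limits of suitably
shifted rescalings of $u^\e$ at singular points of particular types.
Large perturbations of Riemann data are treated, together with the limit
$\e\to0$, in \cite{DYY} for shocks of a uniformly convex flux and in
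\cite{KKS} for composite waves of a nearly cubic flux.

A general entropy solution is far from piecewise smooth. Its shocks may
be dense, and for nonconvex $f$ its variation may be infinite at
positive times. Its structure was described by Bianchini and Marconi
\cite{BM}. To our knowledge, the corresponding description of the
viscous solutions has remained open. We give it in Theorem
\ref{thm:layer}, for every flux that is not affine on an interval.

The question has a counterpart for large times. If $u$ solves \eqref{eq}
with $\e=1$, then $u(Tx,Tt)$ solves it with $\e=1/T$, although with data
depending on $\e$. When $u_0$ has limits at $\pm\infty$, convergence to
a system of shocks and rarefaction waves is known under various
hypotheses on $f$ and $u_0$ (see \cite{IO,Ga,He,HWZ}). Arbitrary bounded
data were considered by Gallay and Scheel \cite{GSch} in the case
$f''>0$. They proved that the limit profiles of any solution include a
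constant or a viscous shock. They also found a solution of Burgers'
equation with a limit profile that is neither, but describes the merging
of two shocks. Their general results start from Oleinik's one-sided
inequality, which requires convexity, and do not estimate how often such
mergers take place.

Theorems \ref{thm:cover} and \ref{thm:time} give this estimate for an
arbitrary flux. As a consequence, bounded solutions stay near steady
states for a set of times of density one. For reaction-diffusion
equations on $\R$, this property was proved by Gallay and Slijep\v
cevi\'c \cite{GS1,GS2} by means of the gradient structure.

We list our hypotheses in Subsection \ref{s:hyp}, state the theorems in
Subsection \ref{s:thms}, and describe the method in Subsection
\ref{s:outline}.

\subsection{Standing hypotheses}\label{s:hyp}
We fix $M>0$ and assume throughout:
\begin{description}
\item[(F)] $f\in C^2(\R)$, and all solutions under consideration take
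values in $I:=[-M,M]$.
\end{description}
By the maximum principle, the second requirement is only a bound on the
data. Constants may depend on $f$ and $M$ without mention. We write
$L:=\max_I|f'|$.

The following condition is assumed only where it is stated:
\begin{description}
\item[(N)] There is no nontrivial subinterval of $I$ on which $f$ is
affine.
\end{description}
It holds for every analytic $f$ that is not affine. It permits
infinitely many inflection points, of any order of degeneracy.

\subsection{Theorems on shock layers and large-time behavior}
\label{s:thms}
With a solution $u$ of \eqref{eq} we associate the map
\begin{equation}\label{gamma}
\ga:=(u,w),\qquad w:=f(u)-\e u_x.
\end{equation}
Let $\cW$ be the set of functions $\vp:\R\to I$ that satisfy
\begin{equation}\label{ode}
\vp'=f(\vp)-\ell(\vp)
\end{equation}
for some affine function $\ell$. If $c$ is the slope of $\ell$, then
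$\vp((x-ct)/\e)$ is a traveling wave of \eqref{eq}. The nonconstant
elements of $\cW$ are the \emph{shock profiles}.

Let $\bar u$ be an entropy solution of \eqref{inv}, taken continuous in
time with values in $L^1_{loc}(\R)$, and let $z=(x_0,t_0)$ with $t_0>0$.
Consider the points of $\R^2$ that belong to the essential range of
$(\bar u,f(\bar u))$ on every neighborhood of $z$. We denote their
convex hull by $\cK(z)$. If the essential limits
\begin{equation}\label{ab}
a:=\bar u(x_0-,t_0),\qquad b:=\bar u(x_0+,t_0)
\end{equation}
exist, we let $S(z)$ be the closed segment joining $(a,f(a))$ and
$(b,f(b))$.

\begin{theorem}\label{thm:layer}
Assume {\rm(N)}. Let $\bar u$ be an entropy solution of \eqref{inv}, and
let $u^\e$ be any solutions of \eqref{eq} such that $u^\e\to\bar u$ in
$L^1_{loc}(\R\times(0,\infty))$ as $\e\to0$. Then the limits \eqref{ab}
exist at every $z\in\R\times(0,\infty)$, and the following holds.
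\begin{itemize}
\item[(i)] For every such $z$,
\[
\dist(\ga^\e(x,t),\cK(z))\to0\quad\text{as }\e\to0,\ (x,t)\to z.
\]
\item[(ii)] The set $\Theta:=\{z:\cK(z)\ne S(z)\}$ is at most countable.
\item[(iii)] If $z\notin\Theta$, then
\[
\liminf\,(b-a)\big(u^\e(y,t)-u^\e(x,t)\big)\ge0
\]
as $\e\to0$ and $(x,t),(y,t)\to z$ with $x<y$.
\item[(iv)] Suppose that $z\notin\Theta$, $a\ne b$, and $S(z)$ meets the
graph of $f$ only at its endpoints. Then there are a shock profile $\vp$
with $\vp(-\infty)=a$, $\vp(\infty)=b$ and functions $\xi^\e$ such that
\[
u^\e(x,t)-\vp\Big(\frac{x-\xi^\e(t)}{\e}\Big)\to0
\quad\text{as }\e\to0,\ (x,t)\to z.
\]
\end{itemize}
\end{theorem}

We call the elements of $\Theta$ \emph{interaction points}. They depend
on $\bar u$ alone. All limits in the theorem are joint limits, with no
relation imposed between $\e$ and $|(x,t)-z|$. The initial values of
$u^\e$ may depend on $\e$.

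\begin{remark}\label{rm}
(i) If $z\notin\Theta$ and $a=b$, the theorem gives $u^\e\to a$ and
$\e u^\e_x\to0$. If $z\notin\Theta$ and $S(z)$ touches the graph of $f$
at interior points, statements (i) and (iii) describe the layer as a
monotone succession of plateaus and shock profiles of a common speed.
Statement (i) excludes overshoots even at interaction points.

(ii) Condition (N) is necessary. If $f'=c$ on $[k,k+\delta]\subset I$,
then
\[
u^\e(x,t)=k+\frac{\delta}{\sqrt{1+t}}
\exp\Big(-\frac{(x-ct)^2}{4\e(1+t)}\Big)
\]
converges in $L^1_{loc}$ to $\bar u\equiv k$, and statement (i) fails on
the whole line $x=ct$.

(iii) The assertions that concern $\bar u$ alone belong to the known
structure theory of entropy solutions (cp.\ \cite{BM,Ma}). We prove them
because we need them in this particular form. The new assertions are
those about $u^\e$.
\end{remark}

The next theorem makes no reference to a limit and includes
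neighborhoods of interaction points. Given $\eta>0$, we call $(x,t)$ an
\emph{$\eta$-irregular point} of a solution $u$ of \eqref{eq} if
\[
\|u(x+\e\,\cdot\,,t)-\vp\|_{C^1([-1/\eta,1/\eta])}\ge\eta
\qquad(\vp\in\cW).
\]

\begin{theorem}\label{thm:cover}
Let $\eta>0$ and let $E\subset\R\times(0,\infty)$ be compact. There is
$C=C(\eta,E)$ such that, for all $\e\in(0,1]$ and all solutions of
\eqref{eq}, the $\eta$-irregular points in $E$ can be covered by
$C\e^{-1/2}$ squares of side $\e$. If {\rm(N)} holds, then $C$ such
squares suffice.
\end{theorem}

Now let $\e=1$. Given a solution $u$ and $\eta,R>0$, let $n(T)$ be the
least number of unit squares that cover the $\eta$-irregular points of
$u$ in the cone $\{|x|\le Rt,\ 1\le t\le T\}$. Let $\omega(u)$ be the
set of limit points of $u(\cdot,t)$ in $C^1_{loc}(\R)$ as $t\to\infty$.

\begin{theorem}\label{thm:time}
Let $\e=1$.
\begin{itemize}
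\item[(i)] There is $C=C(\eta,R)$ such that $n(T)\le C\sqrt T$ for all
solutions and all $T\ge2$. If {\rm(N)} holds, then $n(T)\le C\log T$.
\item[(ii)] Unless $f$ is affine on $I$, there are $\eta$, $R$, and a
solution for which $\liminf_{T\to\infty}n(T)/\log T>0$.
\item[(iii)] For every solution $u$ and every open neighborhood
$\mathcal N$ in $C^1_{loc}(\R)$ of the set of bounded steady states,
\[
\frac1T\,\big|\{t\in(0,T):u(\cdot,t)\notin\mathcal N\}\big|\to0
\quad\text{as }T\to\infty.
\]
In particular, $\omega(u)$ contains a steady state.
\end{itemize}
\end{theorem}

Our arguments give no rate of convergence in Theorem \ref{thm:layer}. We
also do not decide whether the exponent $1/2$ is optimal when (N) fails.

\subsection{Entire solutions and chords}\label{s:outline}
The method comes from the work of Pauthier and Pol\'a\v cik \cite{PP} on
the equation $u_t=u_{xx}+f(u)$, which builds on \cite{Po}. They regard
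each profile of a solution as a planar curve, its spatial trajectory.
The zero number restricts how this curve can meet the trajectories of
steady states. This leads to a description of the entire solutions that
govern the large-time behavior.

For \eqref{eq}, we take as the \emph{spatial trajectory} the curve
$x\mapsto\ga(x,t)$. This curve was studied by Bianchini and Bressan
\cite{BB}, who observed that it moves in the direction of its curvature.
Their length and area functionals control interactions in terms of the
total variation of the data, which is not available to us. The
trajectories of shock profiles are chords of the graph of $f$. Straight
lines therefore take over the role that orbits of steady states have in
\cite{PP}.

By an \emph{entire solution} we mean a solution with $\e=1$ defined on
$\R^2$. We show that the trajectory of an entire solution is either a
point, or a chord, or else it is in the process of withdrawing from some
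half-plane. In the last case, an affine function of $\ga$ loses two sign
changes. We record this event by a set in the $(x,t)$-plane, which we
call a cap. Caps persist under perturbations, so each irregular point of
a solution is accompanied by one. An interaction point of $\bar u$ also
forces a cap, on a larger scale.

It remains to count the caps. Since the data are arbitrary, the usual
zero number has no uniform bound. We count only sign changes of a
definite amplitude, and show that few of them survive until a given
positive time. One outcome is that entire solutions are connections
between sets of traveling waves, in the following sense.

\begin{corollary}\label{co:entire}
Assume {\rm(N)} and let $U$ be an entire solution. If
$|x_n|+|t_n|\to\infty$, then every locally uniform limit of
$U(x_n+\cdot,t_n+\cdot)$ is a constant or a viscous shock.
\end{corollary}

Section \ref{s:prel} contains the basic tools. Entire solutions are
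examined in Section \ref{s:entire}, and caps are counted in Section
\ref{s:count}. In Section \ref{s:fan}, we locate the trajectories of
solutions whose data are weakly close to Riemann data. The theorems are
proved in Section \ref{s:proofs}.

\section{Preliminaries}\label{s:prel}

\subsection{Sign changes for linear parabolic equations}
We consider classical solutions of
\begin{equation}\label{lin}
v_t+d(x,t)v_x=\e v_{xx},\qquad |d|\le L,
\end{equation}
and set $\Lambda:=L+2$. A \emph{path} is a continuous function
$X:[t_0,t_1]\to\R$, identified with its graph. The next lemma is the
classical argument behind the monotonicity of the number of sign changes
(see \cite{Mat}), with a bound on the displacement added.

\begin{lemma}\label{le:path}
Let $v$ solve \eqref{lin} on $\R\times[t_0,t_1]$. Assume that
$\theta<\theta'$, $v\le\theta+A$, and $v(x_1,t_1)>\theta'$. Then there
is a path $X$ on $[t_0,t_1]$ with $X(t_1)=x_1$, along which $v>\theta$
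and
\begin{equation}\label{speed}
|X(t)-x_1|\le\Lambda(t_1-t)+\e\log\frac{2A}{\theta'-\theta}.
\end{equation}
\end{lemma}

\begin{proof}
The function
\[
h:=v-\theta-(\theta'-\theta)\,e^{\Lambda(t-t_1)/\e}
\cosh\frac{x-x_1}{\e}
\]
satisfies $h_t+dh_x-\e h_{xx}<0$ and $h(x_1,t_1)>0$. On the set
$O:=\{h>0\}$ we have $v>\theta$, and $|x-x_1|$ is bounded as in
\eqref{speed}. It suffices to find a path in $O$.

Let $O'$ consist of the points $(y,s)$ that are joined to $(x_1,t_1)$ by
a path on $[s,t_1]$ contained in $O$. Let $(y,s)$ maximize $h$ over the
compact set $\overline{O'}$. The maximum is positive, so $O$ contains a
rectangle $B$ that is a neighborhood of $(y,s)$ in $\R\times[t_0,t_1]$.
Every point of $B$ with time coordinate less than $s$ can be joined by a
segment to a later point of $O'\cap B$, and hence belongs to $O'$. If
$s>t_0$, we obtain $h_t\ge0$, $h_x=0$, $h_{xx}\le0$ at $(y,s)$, which is
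impossible. Thus $s=t_0$, and a path reaching $B$ can be continued
vertically to $t=t_0$.
\end{proof}

The lemma also applies to $-v$. When \eqref{speed} is not needed, it
suffices to know that $v$ is bounded and $v(x_1,t_1)>\theta$. A path
along which $v>\theta$ cannot meet a path along which $v<\theta$, so two
such paths keep their order.

\subsection{Phase plane of traveling waves}
A shock profile $\vp$ is strictly monotone, and its limits at
$\pm\infty$ are consecutive zeros of $f-\ell$. Its trajectory
$(\vp,f(\vp)-\vp')$ is the open chord joining the corresponding points
of the graph of $f$. The slope of $\ell$ thus lies in $[-L,L]$. For a
constant $\vp$, we can take $\ell$ constant. Passing to the limit in
\eqref{ode}, we see that $\cW$ is closed in $C^1_{loc}(\R)$.

Equation \eqref{eq} reads $u_t+w_x=0$. Hence each solution has a
\emph{potential} $V$ with
\[
V_x=u,\qquad V_t=-w,\qquad V_t+f(V_x)=\e V_{xx}.
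\]
A constant $k\in I$ has the potential
\[
P_k(x,t):=kx-f(k)t.
\]
The difference of two potentials solves an equation \eqref{lin}. The
derivatives $u$ and $-w$ of $V$ both solve \eqref{lin} with $d=f'(u)$.
Therefore, so does $\la\circ\ga$ for every affine function
$\la:\R^2\to\R$.

A \emph{$\la$-cap} of $u$ is a set
\[
\{(x,t):t_1\le t\le t_2,\ Y_1(t)\le x\le Y_2(t)\},
\]
where $t_1<t_2$ and $Y_1<Y_2$ are paths, such that $\la\circ\ga<0$ on
its top and its two sides, while $\la\circ\ga>2$ at some point of its
bottom. These conditions are stable under small uniform perturbations of
$\la\circ\ga$.

We use two symmetries. The substitution $x\mapsto-x$ replaces $f$ by
$-f$, and $u\mapsto-u$ replaces $f(u)$ by $-f(-u)$. Both preserve (F)
and (N).

\subsection{Inner limits and entire solutions}
Let $u$ be a solution with $\e=1$ on $\R\times(s,\infty)$. By interior
$L^p$ and Schauder estimates, $u$ is bounded in
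$C^{2+\alpha,1+\alpha/2}(\R\times[s+1,\infty))$, for any
$\alpha\in(0,1)$, by a constant independent of the solution. The same
holds for $w$, as one sees by applying Schauder estimates to difference
quotients of $V$ in $t$. For general $\e$, scaling gives
\begin{equation}\label{est}
|\ga|+\e|\ga_x|\le C\qquad(t\ge s+\e).
\end{equation}
In particular, the potentials are uniformly Lipschitz there.

Let $u_n$ be solutions on $\R\times(s,\infty)$ with $\e=\e_n\to0$, and
let $\inf t_n>s$. Along a subsequence, the functions
$u_n(x_n+\e_n\cdot,t_n+\e_n\cdot)$ converge in $C^{2,1}_{loc}(\R^2)$ to
an entire solution $U$. We call $U$ an \emph{inner limit} at
$(x_n,t_n)$. For entire solutions, we write $W:=f(U)-U_x$.

\section{Spatial trajectories of entire solutions}\label{s:entire}
Condition (N) is not needed in this section. The first lemma corresponds
to the squeezing lemma of \cite[Section 2.4]{PP}, with parallel lines in
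place of nested periodic orbits.

\begin{lemma}\label{le:squeeze}
Let $U$ be an entire solution with values in $[a,b]$, and let $g$ be the
largest convex function below $f$ on $[a,b]$. Then $W\ge g(U)$.
\end{lemma}

\begin{proof}
Let $\ell$ be affine with $\ell\le f$ on $[a,b]$, and set
$\mu:=\inf_{\R^2}(W-\ell(U))$. We have to show that $\mu\ge0$. After
replacing $U$ by a limit of its translates, we may assume that the
infimum is attained at the origin. By the strong maximum principle,
$W-\ell(U)\equiv\mu$ at $t=0$. Then
$U_x=f(U)-\ell(U)-\mu\ge-\mu$ on $\R\times\{0\}$. Since $U$ is bounded,
$\mu\ge0$.
\end{proof}

\begin{lemma}\label{le:cap}
Let $U$ be an entire solution with $U(\cdot,0)\notin\cW$. Then, for some
affine $\la$, $U$ has a $\la$-cap contained in $\R\times[-1,1]$.
\end{lemma}

\begin{proof}
We first work at $t=0$. As $U$ is not constant, the set $\{U_x\ne0\}$
has a component $J$. The slope $c:=W_x/U_x$ of the trajectory is of
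class $C^1$ on $J$. Suppose that it is constant. Then $W=\ell(U)$ for an
affine $\ell$, so $U$ solves \eqref{ode} on $\overline J$. At a finite
endpoint of $J$ we would have $U_x=0$, and uniqueness for \eqref{ode}
would make $U$ constant on $J$. Hence $J=\R$ and $U(\cdot,0)\in\cW$,
contrary to the assumption.

Thus $c'(x_0)\ne0$ for some $x_0\in J$. The function $W-c(x_0)U$ has a
nondegenerate critical point at $x_0$. Subtracting a constant and
multiplying by another, we obtain an affine function $v$ of $(U,W)$ with
$v=v_x=0$ and $v_{xx}=-2$ at $(x_0,0)$. By \eqref{lin}, also $v_t=-2$
there, so
\[
v(x_0+\xi,t)=-\xi^2-2t+o(\xi^2+|t|).
\]
Consider the rectangle $|\xi|\le2r$, $|t|\le r^2$. On its top and sides,
$v\le-2r^2+o(r^2)$. At the midpoint of its bottom, $v=2r^2+o(r^2)$. For
small $r$, it is a cap for $2v/r^2$.
\end{proof}

We now pass from entire solutions to general ones. This step takes the
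place of the robustness lemma for multiple zeros used in \cite{PP}. Let
$\la_1,\la_2,\dots$ enumerate the affine functions on $\R^2$ with
rational coefficients.

\begin{lemma}\label{le:robust}
For every $\eta>0$, there is an integer $n\ge2$ with the following
property. If $u$ is a solution with $\e=1$ on $\R\times(-n,\infty)$ and
the origin is $\eta$-irregular, then $u$ has a $\la_i$-cap in
$[-n,n]\times[-1,1]$ for some $i\le n$.
\end{lemma}

\begin{proof}
Otherwise, there is a counterexample $u_n$ for each $n$. A subsequence
converges to an entire solution $U$ for which the origin is
$\eta$-irregular, so $U(\cdot,0)\notin\cW$. Lemma \ref{le:cap} provides
a $\la$-cap of $U$. By stability, the same set is a $\la_i$-cap of $U$
for some $i$, and then of $u_n$ for all large $n$ in the subsequence.
This is a contradiction.
\end{proof}

\section{A bound on the number of caps}\label{s:count}
In this section, $u$ is any solution of \eqref{eq} with $\e\le1$. We set
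\[
\nu(\e):=1\ \text{ if (N) holds},\qquad
\nu(\e):=\e^{-1/2}\ \text{ otherwise}.
\]

\begin{proposition}\label{pr:count}
Let $\la$ be affine, $0<\sigma\le1$, and $R>4\sigma$. There is
$C=C(\la,\sigma,R)$ such that, if $\e\le\sigma$, any family of pairwise
disjoint $\la$-caps of $u$ in $[-R,R]\times[4\sigma,R]$ has at most
$C\nu(\e)$ members.
\end{proposition}

We first bound the number of oscillations of $u$ itself, and then pass
to $\la\circ\ga$.

\subsection{The lifetime of an oscillation}
For $k<k'$, let
\[
\rho(k,k'):=\min_{\ell\text{ affine}}\ \max_{[k,k']}|f-\ell|.
\]
Condition (N) says that $\rho(k,k')>0$ whenever $[k,k']\subset I$.
Statement (i) below is a viscous counterpart of the length estimate of
Marconi \cite{Ma} for entropy solutions. Statement (ii) is a standard
use of mass and energy; see \cite{LPR} for a related application.

\begin{lemma}\label{le:bump}
Let $k<k'$, and let $Y_1<X<Y_2$ be paths on $[t_0,t_1]$ such that $u<k$
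along $Y_1$ and $Y_2$, and $u>k'$ along $X$. Set
$D:=Y_2(t_0)-Y_1(t_0)$ and
\[
m:=\max\Big\{\int_x^y(u(\xi,t_0)-k)\,d\xi:\
Y_1(t_0)\le x\le X(t_0)\le y\le Y_2(t_0)\Big\}.
\]
Then
\begin{itemize}
\item[(i)] $\rho(k,k')\,(t_1-t_0)\le m\le2MD$;
\item[(ii)] $\e\,(k'-k)^3(t_1-t_0)\le9M^3D^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $\kappa\in[k,k']$, the function $G_\kappa:=V-P_\kappa$ solves an
equation \eqref{lin}. Its derivative $u-\kappa$ is negative along $Y_1$
and positive along $X$. Consider the minimum of $G_\kappa+\delta t$,
where $\delta>0$, over the region between these paths. By the signs of
the derivative, it is not attained on either path. By \eqref{lin}, it is
not attained between them at a time $t>t_0$. We let $\delta\to0$, and
argue in the same way for the maximum between $X$ and $Y_2$. This gives,
for $t\in[t_0,t_1]$,
\[
\min_{[Y_1(t_0),X(t_0)]}G_\kappa(\cdot,t_0)\le G_\kappa(X(t),t)
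\le\max_{[X(t_0),Y_2(t_0)]}G_\kappa(\cdot,t_0).
\]
Since $\kappa\ge k$, the two bounds differ by at most $m$. Hence
\[
|G_\kappa(X(t_1),t_1)-G_\kappa(X(t_0),t_0)|\le m
\qquad(\kappa\in[k,k']).
\]
The difference on the left is $(t_1-t_0)f(\kappa)$ plus an affine
function of $\kappa$. This proves the first inequality. The second is
clear.

(ii) Let $\zeta:=(u-k)^+$, and take all integrals over
$[Y_1(t),Y_2(t)]$. If $\Phi\in C^2$ vanishes on $(-\infty,k]$, then
$\Phi(u)$ vanishes near both paths, so
$\frac{d}{dt}\int\Phi(u)=-\e\int\Phi''(u)u_x^2$. By approximation,
\[
\int\zeta\le2MD,\qquad
2\e\int_{t_0}^{t_1}\!\!\int\zeta_x^2\le\int\zeta^2(\cdot,t_0)\le4M^2D.
\]
At each time,
\[
(k'-k)^3\le\Big(\frac32\int\zeta^{1/2}|\zeta_x|\Big)^2
\le\frac92MD\int\zeta_x^2 .
\]
Integration in $t$ yields (ii).
\end{proof}

\begin{lemma}\label{le:osc}
Let $k<k'$, $\sigma>0$, and $R>2\sigma$. There is $C=C(k,k',\sigma,R)$
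such that, for every $t\in[2\sigma,R]$, the interval $[-R,R]$ contains
at most $C\nu(\e)$ disjoint intervals on each of which $u(\cdot,t)$
takes both a value less than $k$ and a value greater than $k'$.
\end{lemma}

\begin{proof}
Choose one point in each interval so that, from left to right, the
values of $u$ are alternately less than $k$ and greater than $k'$. Fix
$k<k_1<k_1'<k'$. By Lemma \ref{le:path}, the points can be followed back
to time $\sigma$ along paths on which $u<k_1$ and $u>k_1'$,
respectively. These paths keep their order, and by \eqref{speed} they
end in a fixed bounded interval. By Lemma \ref{le:bump}, two consecutive
paths with $u<k_1$ end at a distance at least $c/\nu(\e)$ from each
other, where $c>0$ depends only on $k_1$, $k_1'$, and $\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:count}}
Let $v:=\la\circ\ga$, and consider $n$ disjoint caps. Choose a point
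with $v>2$ on the bottom of each. By \eqref{est} and Lemma
\ref{le:path}, these points can be followed back to time $2\sigma$ along
paths $X_1,\dots,X_n$ on which $v>1$. The paths stay in a bounded
interval $J$ that depends only on $\la$ and $R$.

\emph{Step 1.} We claim that, for $i\ne j$ and $t\in[2\sigma,3\sigma]$,
the function $v(\cdot,t)$ is negative somewhere between $X_i(t)$ and
$X_j(t)$. Let $s$ be the bottom time of the $i$-th cap, and assume that
the bottom time of the $j$-th cap is at least $s$. The path $X_j$,
followed backward, starts outside the $i$-th cap. It cannot enter this
cap, because $v<0$ on the top and the sides. Hence one of the lower
corners of the $i$-th cap lies between $X_i(s)$ and $X_j(s)$. Follow
this corner back along a path on which $v<0$. That path remains between
$X_i$ and $X_j$, which proves the claim.

\emph{Step 2.} We choose a suitable time. Multiply \eqref{eq} by
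$\chi(x)u$, where $\chi\ge0$ is a smooth cutoff equal to $1$ on $J$, and
integrate by parts. This gives
$\e\int_{2\sigma}^{3\sigma}\int_Ju_x^2\le C$. Thus, with $p:=\e u_x$,
there is $t_*\in[2\sigma,3\sigma]$ such that
\begin{equation}\label{diss}
\int_Jp^2(x,t_*)\,dx\le C\e.
\end{equation}

\emph{Step 3.} We work at time $t_*$. By Step 1, there are $n-1$
disjoint intervals $[x_j,y_j]\subset J$ with $v(x_j)>1$ and $v(y_j)<0$.
By \eqref{est}, $|v_x|+|p_x|\le C/\e$. In particular, each interval has
length at least $\e/C$. Since $v=\la(u,f(u)-p)$, there is $h=h(\la)>0$
such that, for each $j$,
\[
\max\{|p(x_j)|,|p(y_j)|\}>h\qquad\text{or}\qquad|u(x_j)-u(y_j)|>h.
\]
In the first case, the integral of $p^2$ over $[x_j,y_j]$ is at least a
fixed multiple of $\e$. By \eqref{diss}, this happens for a bounded
number of indices. In the second case, one of the finitely many
intervals $[ih/3,(i+1)h/3]\subset I$, $i\in\mathbb Z$, lies strictly
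between $u(x_j)$ and $u(y_j)$. By Lemma \ref{le:osc}, this happens for
at most $C\nu(\e)$ indices. Hence $n\le C\nu(\e)$. \qed

\section{Spatial trajectories in a Riemann fan}\label{s:fan}
In this section, we assume (N) and fix $a\le b$ in $I$. Let $g$ be the
largest convex function below $f$ on $[a,b]$. Let $u_n$ be solutions on
$\R\times(-1,\infty)$ with $\e=\e_n\to0$, whose potentials satisfy
\begin{equation}\label{riem}
V_n(x,0)\to\max\{ax,bx\}\quad\text{locally uniformly on }\R.
\end{equation}

We recall three standard facts about the equation $V_t+f(V_x)=0$.
Locally uniform vanishing viscosity limits are viscosity solutions
\cite{CL}. Lipschitz viscosity solutions are determined by their initial
values \cite{Is}. For convex Lipschitz initial values $V_0$, the
solution is $(V_0^*+tf)^*$, where $*$ is the Legendre transform
\cite{BE}. In view of \eqref{est}, these facts give
\begin{equation}\label{hopf}
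V_n\to V_\infty:=\max_{k\in[a,b]}P_k
\quad\text{locally uniformly on }\R\times[0,\infty).
\end{equation}
Note that $V_\infty=P_a$ for $x\le-Lt$, that $V_\infty=P_b$ for
$x\ge Lt$, and that
\begin{equation}\label{leg}
\min_{x\in\R}\big(V_\infty(x,t)-kx\big)=-g(k)t\qquad(k\in[a,b]).
\end{equation}

The following proposition is a local relative of the large-time
convergence results in \cite{Ga,He}. For our purposes, it is essential
that only the weak condition \eqref{riem} is imposed on the data.

\begin{proposition}\label{pr:fan}
Let $Q=[-R,R]\times[1/R,R]$ with $R>1$. Then, as $n\to\infty$,
\begin{itemize}
\item[(i)] $\max\{u_n(x,t)-u_n(y,t):(x,t),(y,t)\in Q,\ x\le y\}\to0$;
\item[(ii)] the distance from $\ga_n$ to the graph of $g$ tends to zero
uniformly on $Q$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $R':=(L+1)R$. By \eqref{hopf} and the mean value theorem, for each
$t\in[0,R]$ there are points $x_n^\pm(t)$ with
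$\pm x_n^\pm(t)\in[R',R'+1]$ such that
\begin{equation}\label{ends}
u_n(x_n^-(t),t)\to a,\qquad u_n(x_n^+(t),t)\to b,
\end{equation}
uniformly in $t$.

\emph{Step 1.} Suppose that (i) fails. Along a subsequence, there are
then $k<k'$ with $a,b\notin[k,k']$, and points
$(x_n,t_n),(y_n,t_n)\in Q$ with $x_n<y_n$, such that
$u_n(x_n,t_n)>k'$ and $u_n(y_n,t_n)<k$. Shrink $[k,k']$ slightly. By
Lemma \ref{le:path}, the four points
\[
x_n^-(t_n)<x_n<y_n<x_n^+(t_n)
\]
can be followed back to $t=0$ along paths $Z^-$, $X$, $Y$, $Z^+$ on
which $u_n\notin[k,k']$. The paths stay in a bounded set independent of
$n$.

If $k>b$, we apply Lemma \ref{le:bump}(i) to $Z^-<X<Y$. By \eqref{riem},
the quantity $m$ tends to zero, which contradicts $m\ge\rho(k,k')/R$. If
$k'<a$, the same argument applies to $-u_n$ and $X<Y<Z^+$.

In the remaining case $a<k<k'<b$, we have $Z^-<X<Y<Z^+$. Let
$\kappa:=(k+k')/2$ and $G(x):=V_n(x,0)-\kappa x$, and set
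\[
A^-:=\min_{[Z^-(0),X(0)]}G,\qquad B:=\max_{[X(0),Y(0)]}G,\qquad
A^+:=\min_{[Y(0),Z^+(0)]}G.
\]
Apply Lemma \ref{le:bump}(i) to $u_n$ and $Z^-<X<Y$ with the levels
$\kappa<k'$, and to $-u_n$ and $X<Y<Z^+$ with the levels $-\kappa<-k$.
We obtain
\[
B-A^-\ge\rho(\kappa,k')/R,\qquad B-A^+\ge\rho(k,\kappa)/R.
\]
However, $G$ converges locally uniformly to a convex function, so
$B\le\max\{A^-,A^+\}+o(1)$. This contradiction proves (i).

\emph{Step 2.} Since $R$ is arbitrary, (i) and \eqref{ends} show that
every inner limit at points of a compact subset of $\{t>0\}$ is
nondecreasing in $x$ and has values in $[a,b]$. Together with Lemma
\ref{le:squeeze}, this gives
\begin{equation}\label{between}
g(U)\le W\le f(U)
\end{equation}
for all such inner limits.

Suppose that (ii) fails. Along a subsequence, there are
$(x_n,t_n)\in Q$ with $\ga_n(x_n,t_n)\to(k,g(k)+3\delta)$, where
$k\in[a,b]$, $\delta>0$, and $g(k)+3\delta\le f(k)$. Let
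$(\alpha,\beta)\subset(a,b)$ be the component of $\{f>g\}$ containing
$k$. On $[\alpha,\beta]$, $g$ agrees with an affine function $\ell$.
Moreover, $\ell\le g$ on $[a,b]$, and $f=\ell$ at $\alpha$ and $\beta$.
Let $J$ be the component of $\{f-\ell>\delta\}$ containing $k$, so that
$\overline J\subset(\alpha,\beta)$.

Set $v_n:=w_n-\ell(u_n)$. By Lemma \ref{le:path}, there are paths $X_n$
on $[t_n/2,t_n]$ with $X_n(t_n)=x_n$ along which $v_n>2\delta$. They lie
in a fixed compact subset of $\{t>0\}$. On this set,
$w_n\le f(u_n)+o(1)$ by \eqref{between}. Hence
$f(u_n)-\ell(u_n)>\delta$ along $X_n$ for large $n$. By continuity,
\begin{equation}\label{trap}
u_n(X_n(t),t)\in J,\qquad v_n(X_n(t),t)>2\delta
\qquad(t_n/2\le t\le t_n).
\end{equation}

\emph{Step 3.} We find a time at which \eqref{trap} fails. Let
\[
\mu_n(t):=\min_{|x|\le R'}\big(V_n(x,t)-kx\big).
\]
By \eqref{hopf} and \eqref{leg}, $\mu_n(t)\to-\ell(k)t$ uniformly on
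$[0,R]$. Since $a<k<b$, every minimizer $y$ is an interior point when
$n$ is large, so $u_n(y,t)=k$. The function $\mu_n$ is Lipschitz, and
wherever it is differentiable,
\[
-\mu_n'(t)-\ell(k)=w_n(y,t)-\ell(k)=v_n(y,t).
\]
The mean of the left side over $[t_n/2,t_n]$ tends to zero. Hence there
are $s_n\in[t_n/2,t_n]$ and $|y_n|<R'$ with $u_n(y_n,s_n)=k$ and
$\limsup v_n(y_n,s_n)\le0$.

Let $U$ be an inner limit at $(y_n,s_n)$. By \eqref{between}, the
function $W-\ell(U)$ is nonnegative, and it vanishes at the origin. By
the strong maximum principle, it vanishes identically at $t=0$. Thus
$U(\cdot,0)$ is a shock profile going from $\alpha$ to $\beta$. Choose
$r$ with $U(-r,0)<\inf J$ and $U(r,0)>\sup J$. By (i) and the first
relation in \eqref{trap}, we have $|X_n(s_n)-y_n|\le r\e_n$ for large
$n$. Consequently, $v_n(X_n(s_n),s_n)\to0$, in contradiction to the
second relation in \eqref{trap}.
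\end{proof}

\section{Interaction points and the proofs of the main results}
\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:layer}}
Normalize the potentials by $V^\e(0,1)=0$. By \eqref{est} and the
convergence of $u^\e$, we have $\ga^\e\to(\bar u,f(\bar u))$
weakly-$*$ in $L^\infty$ on compact subsets of $\{t>0\}$. Hence $V^\e$
converges locally uniformly to a Lipschitz function $\bar V$ with
$(\bar V_x,-\bar V_t)=(\bar u,f(\bar u))$. By continuity in time,
$\bar V_x(\cdot,t)=\bar u(\cdot,t)$ for every $t>0$.

Suppose that one of the limits \eqref{ab} does not exist. Then there are
$k<k'$ and infinitely many disjoint intervals in $(x_0-1,x_0+1)$, each
containing one subinterval on which the mean of $\bar u(\cdot,t_0)$ is
less than $k$ and another on which it is greater than $k'$. For small
$\e$, the function $u^\e(\cdot,t_0)$ has the same property on any given
finite number of these intervals. This contradicts Lemma \ref{le:osc}.
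So the limits exist.

Fix $z=(x_0,t_0)$. By the symmetry $x\mapsto-x$, it suffices to treat
points with $a\le b$. Let $\ell$ be an affine function that agrees with
$f$ at $a$ and $b$, let $c$ be its slope, and let $g$ be as in Section
\ref{s:fan}. The set
\[
H(z):=\{(k,w):a\le k\le b,\ w\le\ell(k)\}
\]
is closed and convex, and it contains the graph of $g$.

We use an intermediate scale. Given $\e_n\to0$ and $z_n\to z$, choose
$r_n\to0$ so slowly that
\[
\e_n+|z_n-z|+\max_B|V^{\e_n}-\bar V|=o(r_n),
\]
where $B\subset\{t>0\}$ is a fixed closed ball centered at $z$. Define
\begin{equation}\label{resc}
u_n:=u^{\e_n}(z+r_n\,\cdot),\qquad
V_n:=r_n^{-1}\big(V^{\e_n}(z+r_n\,\cdot)-\bar V(z)\big).
\end{equation}
Then $u_n$ solves \eqref{eq} with viscosity $\e_n/r_n\to0$ and has the
potential $V_n$. Condition \eqref{riem} holds by \eqref{ab}. The points
corresponding to $z_n$ tend to the origin. The same construction works
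for two sequences of points at once.

\begin{lemma}\label{le:simple}
If $\cK(z)\subset H(z)$, then $g=\ell$ on $[a,b]$, $\cK(z)=S(z)$, and
statements {\rm(i)} and {\rm(iii)} of Theorem \ref{thm:layer} hold at
$z$.
\end{lemma}

\begin{proof}
Consider any sequence \eqref{resc}. Along a subsequence, $V_n$ converges
locally uniformly on $\R^2$ to a Lipschitz function $\hat V$, which is
also the limit of $r_n^{-1}(\bar V(z+r_n\cdot)-\bar V(z))$. Therefore,
$(\hat V_x,-\hat V_t)\in\cK(z)$ almost everywhere. By assumption,
$\cK(z)$ is the convex hull of points of the graph of $f$ that lie in
$H(z)$. So every $(k,w)\in\cK(z)$ satisfies
\[
w-f(a)\ge-L(k-a),\qquad w-f(b)\ge-L(b-k),\qquad w\le\ell(k).
\]

The first two inequalities say that $\hat V-P_a$ is nondecreasing in the
direction $(L,-1)$ and that $\hat V-P_b$ is nondecreasing in the
direction $(-L,-1)$. Both functions are nonnegative at $t=0$, hence also
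for $t\le0$. Next, $P_a$ and $P_b$ have the same derivative $-\ell(0)$
in the direction $(c,1)$. The third inequality thus says that
$\hat V-\max\{P_a,P_b\}$ is nondecreasing in this direction. This
function vanishes at $t=0$, so it is nonpositive for $t\le0$. We
conclude that
\begin{equation}\label{past}
\hat V=\max\{P_a,P_b\}\qquad(t\le0).
\end{equation}

In particular, $\hat V(x,-1)=\ell(0)+\max\{a(x+c),b(x+c)\}$. The results
of Section \ref{s:fan} therefore apply with the origin moved to
$(-c,-1)$. Formula \eqref{hopf} gives
\[
0=\hat V(0,0)=\ell(0)+\max_{k\in[a,b]}(kc-f(k))=\max_{[a,b]}(\ell-f).
\]
Hence $g=\ell$, and the graph of $g$ is $S(z)$. Proposition \ref{pr:fan}
now applies in a neighborhood of $(0,0)$. Since the sequences were
arbitrary, it yields statement (iii) of the theorem, as well as
\[
\dist(\ga^\e(x,t),S(z))\to0\quad\text{as }\e\to0,\ (x,t)\to z.
\]
By the weak convergence of $\ga^\e$ and the convexity of $S(z)$, it
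follows that $\cK(z)\subset S(z)$. By \eqref{past}, $\cK(z)$ contains
both endpoints of $S(z)$. Thus $\cK(z)=S(z)$.
\end{proof}

\begin{lemma}\label{le:inter}
If $\cK(z)\not\subset H(z)$, then there is $i$ such that every
neighborhood of $z$ contains a $\la_i$-cap of $u^\e$ for all
sufficiently small $\e$.
\end{lemma}

\begin{proof}
A point of $\cK(z)\setminus H(z)$ can be strictly separated from the
graph of $g$ by a line. Hence there are $i$ and $\delta>0$ such that
$\la_i>2$ at this point and $\la_i<-2\delta$ on the graph of $g$.

Suppose that, for some sequence $\e_n\to0$, a fixed neighborhood of $z$
contains no $\la_i$-cap of $u^{\e_n}$. In every ball centered at $z$, we
have $\la_i(\bar u,f(\bar u))>2$ on a set of positive measure. By weak
convergence, there are $z_n\to z$ with $\la_i(\ga^{\e_n}(z_n))>2$ for
large $n$.

Pass to the variables of \eqref{resc}, in which $z_n$ becomes
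$(x_n,t_n)\to(0,0)$. By Proposition \ref{pr:fan}(ii), for large $n$ we
have $\la_i\circ\ga_n<-\delta$ on $[-3\Lambda,3\Lambda]\times\{1\}$. By
Lemma \ref{le:path}, the endpoints of this segment can be followed back
to time $t_n$ along paths on which $\la_i\circ\ga_n<0$. By
\eqref{speed}, these paths satisfy $\Lambda\le|x|\le5\Lambda$, so they
end on opposite sides of $x_n$. The region between them is a
$\la_i$-cap. In the original variables, it lies within a distance
$O(r_n)$ of $z$, which is a contradiction.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:layer}]
By Lemma \ref{le:simple}, a point $z$ with $a\le b$ belongs to $\Theta$
exactly when $\cK(z)\not\subset H(z)$. Lemma \ref{le:inter} assigns an
index $i$ to each such point. Suppose that $m$ points of a compact set
have the same index. For small $\e$, the solution $u^\e$ then has $m$
disjoint $\la_i$-caps in a fixed compact neighborhood of this set. By
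Proposition \ref{pr:count}, $m$ is bounded. This proves (ii). Lemma
\ref{le:simple} gives (iii), and also (i) for $z\notin\Theta$.

To prove (i) for $z\in\Theta$, let $\cK_\delta$ be the closed
$\delta$-neighborhood of $\cK(z)$. It is convex, and it contains
$\cK(z')$ for all $z'$ near $z$. Since $\Theta$ is countable, there are
arbitrarily small rectangles $Q$ centered at $z$ with
$\partial Q\cap\Theta=\emptyset$. Fix a sufficiently small one. By the
case already proved and compactness, $\ga^\e\in\cK_{2\delta}$ on
$\partial Q$ for small $\e$. The maximum principle, applied to
$\la\circ\ga^\e$ for all affine $\la$, extends this inclusion to $Q$. As
$\delta$ is arbitrary, (i) follows.

Finally, we prove (iv), with $a<b$. By Lemma \ref{le:simple} and the
hypothesis, $f>\ell$ on $(a,b)$. Hence the solution $\vp$ of \eqref{ode}
with $\vp(0)=(a+b)/2$ goes from $a$ to $b$. Let $\xi^\e(t)$ be a point
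nearest to $x_0$ at which $u^\e(\cdot,t)=\vp(0)$; set $\xi^\e(t):=x_0$
if there is none.

Take $\e_n\to0$ and $z_n=(x_n,t_n)\to z$. By \eqref{resc},
\eqref{riem}, and the mean value theorem, $u^{\e_n}(\cdot,t_n)$ takes
values close to $a$ and close to $b$ within the distance $r_n$ of $x_0$.
So the value $\vp(0)$ is attained for large $n$, and
$\xi_n:=\xi^{\e_n}(t_n)\to x_0$. By (i), every inner limit at
$(\xi_n,t_n)$ satisfies $W=\ell(U)$. Therefore,
\[
u^{\e_n}(\xi_n+\e_n\,\cdot\,,t_n)\to\vp\quad\text{locally uniformly.}
\]
This proves the assertion along subsequences on which
$(x_n-\xi_n)/\e_n$ is bounded. If this quotient tends to $\infty$, then
(iii) gives $\liminf u^{\e_n}(z_n)\ge\vp(s)$ for every $s$, while (i)
gives $\limsup u^{\e_n}(z_n)\le b$. Hence $u^{\e_n}(z_n)\to b$. The case
of the limit $-\infty$ is symmetric.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:cover} and \ref{thm:time}}

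\begin{proof}[Proof of Theorem \ref{thm:cover}]
The assertion is trivial for $\e$ bounded away from zero. Let $n$ be as
in Lemma \ref{le:robust}. Choose $\sigma$ and $R$ so that $E$ lies in
the interior of $[-R,R]\times[4\sigma,R]$. If $\e$ is small, depending
only on $\eta$ and $E$, we can apply Lemma \ref{le:robust} to
$u(z+\e\,\cdot)$ at every $\eta$-irregular point $z\in E$. It gives a
$\la_i$-cap, $i\le n$, contained in
\[
z+[-n\e,n\e]^2\subset[-R,R]\times[4\sigma,R].
\]
Take a maximal set of $\eta$-irregular points of $E$ for which these
squares are disjoint. By Proposition \ref{pr:count}, applied to
$\la_1,\dots,\la_n$, it has at most $C\nu(\e)$ elements. The concentric
squares of side $4n\e$ cover all $\eta$-irregular points of $E$, and
each is a union of $16n^2$ squares of side $\e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:entire}]
Apply Theorem \ref{thm:cover} to $U(Tx,T(t-2))$, with $\e=1/T$ and
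$E=[-1,1]\times[1,3]$. The $\eta$-irregular points of $U$ in $[-T,T]^2$
are covered by a number of unit squares that does not depend on $T$.
Hence, for each $\eta$, the $\eta$-irregular points form a bounded set.
Since $\cW$ is closed, any limit $\tilde U$ as in the corollary
satisfies $\tilde U(\cdot,t)\in\cW$ for all $t$. By uniqueness for the
Cauchy problem, it is a traveling wave.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
(i) Apply Theorem \ref{thm:cover} to $u(2^jx,2^jt)$, with $\e=2^{-j}$
and $E=[-2R,2R]\times[1,2]$. Then sum over $0\le j\le\log_2T$.

(ii) By symmetry, we may assume that $f''<0$ on an interval
$[a,b]\subset I$. Pick $k\in(a,b)$ and a small $\delta>0$. Let $u_0$
take the values $a$, $k$, $b$ on the intervals
\[
[1,\tfrac32-\delta),\qquad[\tfrac32-\delta,\tfrac32+\delta),\qquad
[\tfrac32+\delta,2),
\]
respectively. Extend it to $x>0$ by $u_0(2x)=u_0(x)$, and set $u_0=a$
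for $x\le0$. In the entropy solution, the shocks from $a$ to $k$ and
from $k$ to $b$ merge at a point $z$, at a time of order $\delta$,
before any other wave arrives. Fix a small rectangle $Q$ centered at $z$
whose lateral sides lie in the open regions where $\bar u=a$ and
$\bar u=b$.

Let $\Delta$ be the closed triangle with vertices on the graph of $f$
above $a$, $k$, $b$. Let $\ell$ be the affine function that agrees with
$f$ at $a$ and $b$, and set $h:=f(k)-\ell(k)>0$. For the solutions
$u^\e$ of \eqref{eq}, \eqref{ic}, define $v^\e:=w^\e-\ell(u^\e)$. By
Theorem \ref{thm:layer}(i), $\dist(\ga^\e,\Delta)\to0$ uniformly on $Q$.
(The theorem applies because we may change $f$ outside $[a,b]$ so that
(N) holds.) It also shows that $v^\e\to0$ uniformly on the top of $Q$
and near its sides, and that $v^\e\to h$ at some point of its bottom.
Hence, for small $\e$, the maximum of $v^\e$ over some horizontal
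section of $Q$ equals $h/2$. It is attained at a point $z^\e$ that stays
away from the sides.

Let $U$ be any inner limit at the points $z^\e$. The trajectory of
$U(\cdot,0)$ lies in $\Delta$, and along it $W-\ell(U)$ attains the
maximum $h/2$. The graph of $f$ meets $\Delta$ only at the vertices. So
any trajectory of an element of $\cW$ that lies in $\Delta$ is a vertex
or an open side. Along it, $W-\ell(U)$ is identically $0$, identically
$h$, or strictly monotone. Therefore, $U(\cdot,0)\notin\cW$.

Since $\cW$ is closed, there is $\eta>0$ such that $z^\e$ is
$\eta$-irregular for all small $\e$. For $\e=2^{-j}$, we have
$u^\e(x,t)=u^1(2^jx,2^jt)$. Thus $u^1$ has an $\eta$-irregular point in
$2^jQ$ for every large $j$, and (ii) follows.

(iii) The closure $\mathcal X$ of $\{u(\cdot,t):t\ge1\}$ in
$C^1_{loc}(\R)$ is compact. By parabolic estimates and uniqueness,
\eqref{eq} defines a continuous semiflow on it. Let $\pi$ be any weak
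limit point, as $T\to\infty$, of the probability measures
$T^{-1}\int_1^{T+1}\delta_{u(\cdot,t)}\,dt$. Then $\pi$ is invariant. By
(i), it vanishes on each of the open sets
\[
\Big\{\psi\in\mathcal X:\
\inf_{\vp\in\cW}\|\psi-\vp\|_{C^1([-j,j])}>1/j\Big\},
\qquad j=1,2,\dots.
\]
Their union is $\mathcal X\setminus\cW$, so $\pi$ is concentrated on
$\cW$. By the Poincar\'e recurrence theorem, $\pi$-almost every point is
recurrent. A shock of nonzero speed converges locally uniformly to a
constant and is not recurrent. Hence $\pi$ is concentrated on steady
states. Since this holds for every limit point $\pi$ and
$\mathcal X\setminus\mathcal N$ is closed, the stated limit follows.
Finally, the support of $\pi$ is contained in $\omega(u)$, which
therefore contains a steady state.
\end{proof}

\end{document}
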